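\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\C{\mathscr{C}}
\def\OO{\mathscr{O}}
\def\A{\mathscr{A}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Res}{Res}
\newtheorem{them}{Theorem}[section]
\newtheorem{pro}[them]{Proposition}
\newtheorem{lem}[them]{Lemma}
\newtheorem{cor}[them]{Corollary}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}

\title{Fano manifolds of small coindex and weighted complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Fano $n$-fold of Picard number $1$ and coindex $c$ whose fundamental linear system has no base points. We show that for $n\geq C_\varepsilon c^{1+\varepsilon}$, the manifold $X$ is a weighted complete intersection if and only if its Betti number $b_{2c}$ is $1$. When $n$ is large and $c\leq\sqrt n-2$, no topological condition is needed. The proof determines the equations of the variety of minimal rational tangents.
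\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a Fano $n$-fold with ${\rm Pic}(X)=\ZZ H$, where $H$ is ample, and write $-K_X=i_XH$. The number $c:=n+1-i_X$ is the {\it coindex}. We call $X$ a {\it weighted complete intersection} if the ring $R:=\bigoplus_k H^0(X,kH)$ is a complete intersection (cf.\ \cite{Mo}). Fano manifolds with $c\leq3$ were classified by Kobayashi--Ochiai, Fujita, Mukai and Mella \cite{KO,F,Mu,Me}. In large dimension their lists contain only weighted complete intersections. Hartshorne's conjecture \cite{Har} suggests that this should remain true whenever $n/c$ is large.

For very ample $H$, lines have been used to prove criteria of this kind under assumptions on the degree or on the defining equations. For instance, Ionescu and Russo \cite{IR} treated manifolds defined by quadrics. In his study of chains of minimal rational curves, Watanabe \cite{Wa} also dealt with the double covers of coindex $3$, and showed that their varieties of minimal rational tangents are smooth. Here we allow any coindex and assume only that $H$ is spanned. Thus $X$ is a covering of $\PP^n$. Its degree can be exponential in $c$, and no bound on the number of generators of $R$ is given in advance.

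Let $\delta=\delta(c)$ be the largest number of divisors of a positive integer $\leq33c$. Recall that $\delta=O_\varepsilon(c^\varepsilon)$ for every $\varepsilon>0$. As in \cite{HK,Wa}, ${\rm loc}^1(x)$ denotes the union of the minimal rational curves through a general point $x$.

\begin{them}\label{main}
There is an absolute constant $C$ with the following property. Let $X$ be a Fano $n$-fold of Picard number $1$ and coindex $c\geq1$. Assume that $H$ is spanned and
\begin{equation}\label{range}
n\geq C\,c\,\delta^2\log^2(2c).
\end{equation}
Then the following are equivalent.
\begin{enumerate}
\item $X$ is a weighted complete intersection.
\item $b_{2c}(X)=1$.
\item The class of ${\rm loc}^1(x)$ in $H^{2c}(X,\QQ)$ is proportional to $H^c$.
\end{enumerate}
In this case the variety of minimal rational tangents is a complete intersection of some multidegree $(\alpha_1+1,\dots,\alpha_c+1)$, and $X$ is a complete intersection of the same multidegree in $\PP(1^{n+1},\alpha_1,\dots,\alpha_c)$.
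\end{them}

The implication (ii)$\Rightarrow$(i) is a converse to the Lefschetz theorem. The right side of \eqref{range} is $c^{1+o(1)}$, and a bound at least linear in $c$ is necessary. Indeed, smooth linear sections of index $2$ of the Grassmannians $G(2,m)$, $m\geq5$, satisfy (ii) but not (i).

Since the index and the Betti numbers are deformation invariants, we obtain:

\begin{cor}
Let $X$ be a Fano manifold of Picard number $1$ satisfying \eqref{range}, with $H$ spanned. If $X$ is deformation equivalent to a weighted complete intersection, then it is one.
\end{cor}

By using chains of two lines, we verify (iii) when in addition $n\geq c^2+4c$ (Proposition~\ref{two}). This gives a classification without topological assumptions.

\begin{them}\label{sqrt}
There is an absolute constant $n_0$ such that every Fano manifold of Picard number $1$, dimension $n\geq n_0$ and coindex $c\leq\sqrt n-2$, with $H$ spanned, is a weighted complete intersection.
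\end{them}

These results fall short of the full expectation. We do not treat the case where $|H|$ has base points, we do not reach a linear bound, and we do not prove that (ii) is automatic in the whole range \eqref{range}.

We work on the variety of minimal rational tangents, whose normal bundle has rank $c$ however many generators $R$ has. In Section~3 we show that its Chern roots are integers. This uses Schwarzenberger's conditions, in the spirit of \cite{BV}. In Section~4 we compute the Hilbert series of $R$ from these roots. The key step is Section~5, which shows that each new equation is everywhere transversal to the previous ones. Its estimate is modelled on Tur\'an's power sum method \cite{T}. In Section~6 we recover $R$ from the fundamental forms at a general point, a point of view taken from \cite{FuH}. Constructing a complete intersection one equation at a time from its Hilbert series also appears in \cite{D}, for embedded manifolds of small degree.

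All varieties are complex. For a vector bundle $E$, $\PP(E)$ is the space of its rank one quotients and $\xi_E$ is the tautological class. From now on $X$ is as in Theorem~\ref{main}, with $C$ sufficiently large. All implied constants are absolute.

\section{Varieties of minimal rational tangents of coverings of $\PP^n$}

Choose $x_0,\dots,x_n\in R_1$ without common zeros. They define a finite morphism $f:X\to\PP^n$. By Kodaira vanishing and Horrocks' criterion, $f_*\OO_X=\bigoplus\OO(-k_j)$ with $k_j\geq0$. Since $H^n(X,(1-i_X)H)=0$, we have $k_j\leq c$. Hence $R$ is a free $\CC[x_0,\dots,x_n]$-module with a basis in degrees $\leq c$, and
\begin{equation}\label{PX}
\sum_k(\dim R_k)z^k=\frac{P_X(z)}{(1-z)^{n+1}},
\end{equation}
where $P_X$ has degree $\leq c$ and nonnegative coefficients.

A {\it line} is a rational curve of $H$-degree $1$. It is mapped isomorphically onto a line in $\PP^n$. Since $2i_X>n+1$, Mori's theorem shows that lines cover $X$, so they are the minimal rational curves. Fix a general point $x$. Then $f$ is \'etale at $x$ and every line through $x$ is free. We may assume $f(x)=(1:0:\dots:0)$. Put
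\[
S:=\CC[x_1,\dots,x_n],\qquad p:=i_X-2=n-1-c.
\]
For $u\in R_k$, write the Taylor expansion of $u/x_0^k$ at $x$ as
\[
\sum_m u_m(x_1/x_0,\dots,x_n/x_0),\qquad u_m\in S_m.
\]
Let $\C\subset\PP^{n-1}$ be the set of tangent directions of lines through $x$, and let $h$ be its hyperplane class.

\begin{pro}\label{vmrt}
$\C$ is smooth, connected, non-degenerate and of dimension $p$. It is cut out as a scheme by forms of degree $\leq2c$.
\end{pro}

\begin{proof}
Let $v$ be a point of $\CC^n\setminus\{0\}$ with values in a $\CC$-algebra. Since $f$ is \'etale at $x$, the line $t\mapsto(1:tv)$ has at most one lift through $x$. If it has one, then $b_m(v)=0$ for every basis element $b$ of $R$ and every $m$ with $\deg b<m\leq2c$.

Conversely, suppose these equations hold. The polynomials $\sum_{m\leq\deg b}b_m(v)t^m$ satisfy the multiplication table of the basis modulo $t^{2c+1}$. The table has degree $\leq2c$, so they satisfy it exactly and define a lift.

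Thus these forms define in $\PP^{n-1}$ the scheme of lines through $x$. By freeness it is smooth of pure dimension $p$. It is connected because $2p\geq n-1$. A smooth variety of minimal rational tangents with $2p>n-3$ is non-degenerate when the Picard number is $1$ (\cite{Hw}; see \cite[Proposition 3.1]{Wa}).
\end{proof}

Set $E:=N_{\C/\PP^{n-1}}(-1)$. It has rank $c$ and is a quotient of $\OO_\C^{\oplus n}$. Set $Z:={\rm loc}^1(x)$. The morphism $f$ maps $Z\setminus\{x\}$ isomorphically onto the cone over $\C$ with its vertex removed. The hyperplane $x_0=0$ therefore gives an embedding $\sigma:\C\to X$ with $\sigma^*H=h$ and $\sigma_*1=[Z]\cdot H$.

\begin{lem}\label{restrict}
In the Grothendieck group of $\C$ we have
\[
\sigma^*T_X=(n+1)\OO(1)-\OO+E-E(1).
\]
Moreover $\sigma^*[Z]=c_c(E)$.
\end{lem}

\begin{proof}
For a line $l\ni x$, the bundle $N_{l/X}$ is nef and injects into $N_{f(l)/\PP^n}=\OO(1)^{n-1}$. Hence $T_X|_l=\OO(2)\oplus\OO(1)^p\oplus\OO^c$.

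The positive summands form a subbundle $T^+$ on the universal line over $\C$. The sections of $T_X|_l$ vanishing at $x$ span $T^+$ away from $x$, and their derivatives span it at $x$. So $T^+$ is the tangent bundle of $Z$ away from $x$, and it is the affine tangent space of $\C$ at $x$. The quotient by $T^+$ is trivial on each line and restricts to $E$ along the section lying over $x$. It is therefore the pull-back of $E$.

Thus the normal bundle of $Z\setminus\{x\}$ restricts to $E$ on $\sigma(\C)$. Both assertions follow, since $\sigma^*T_X=T_\C+\OO(1)+E$ and $T_\C=n\OO(1)-\OO-E(1)$.
\end{proof}

The next lemma is a standard multiplicity estimate (cf.\ \cite{Na,HK}).

\begin{lem}\label{mult}
If $u\in R_k$ vanishes at $x$ to order exactly $m>k$, then $u_m$ has multiplicity at least $m-k$ at every point of $\C$.
\end{lem}

\begin{proof}
Let $j$ be the order of $u$ along a line $l\ni x$. The leading term of $u$ is a nonzero section of ${\rm Sym}^jN_{l/X}^*\otimes\OO(k)$ vanishing to order at least $m-j$ at $x$. Since $N_{l/X}$ is nef, $m-j\leq k$. In our coordinates $l$ is a linear subspace, so $u_m$ also vanishes to order at least $j$ along it.
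\end{proof}

We shall use the following theorem several times.

\begin{them}[Barth--Larsen, \cite{La}]\label{BL}
Let $W\subset\PP^{q+e}$ be a connected submanifold of dimension $q$. Then $\pi_i(\PP^{q+e},W)=0$ for $i\leq q-e+1$. In particular $H^i(\PP^{q+e},\ZZ)\to H^i(W,\ZZ)$ is an isomorphism for $i\leq q-e$.
\end{them}

\section{Chern roots of the normal bundle}

We begin with a form of B\'ezout's inequality.

\begin{lem}\label{bezout}
Let $W$ be a projective manifold of dimension $q$ with an ample class $h$. Let $F\to G$ be a generically surjective map from a spanned bundle to an ample bundle of rank $g+1$. Let $V\subset\PP(F)$ be the closure of the image of $\PP(G)\dashrightarrow\PP(F)$. Then
\[
0\leq\xi_F^{g+m}h^{q-m}\cdot V\leq\xi_G^{g+m}h^{q-m}\qquad(0\leq m\leq q).
\]
If the second inequality is an equality for $m=q$, then $F\to G$ is surjective.
\end{lem}

\begin{proof}
On the closure of the graph we have $\xi_F=\xi_G-D$, where $D$ is an effective Cartier divisor which is zero only if $F\to G$ is surjective. There $\xi_F,\xi_G,h$ are nef and $\xi_F+\xi_G$ is ample. The assertions follow from
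\[
\xi_G^{g+m}-\xi_F^{g+m}=D\sum_{i+j=g+m-1}\xi_F^i\xi_G^j.\qedhere
\]
\end{proof}

By Theorem~\ref{BL} we can write $c(E)=\prod_{i=1}^c(1+\alpha_ih)$ with $\alpha_i\in\CC$.

\begin{pro}\label{roots}
The $\alpha_i$ are integers and $1\leq\alpha_i\leq32c$.
\end{pro}

\begin{proof}
First we bound $a:=\max|\alpha_i|$, say $a=|\alpha_1|$. Define $s_m$ by $\sum s_mz^m=\prod(1-\alpha_iz)^{-1}$. Proposition~\ref{vmrt} gives a generically bijective map $E\to\OO(2c)^{\oplus c}$. By Lemma~\ref{bezout},
\[
0\leq s_m\leq\binom{m+c-1}{m}(2c)^m\leq2^{3c}(2c)^m\qquad(m\leq2c).
\]
Compare the coefficients of $z^{2c}$ in
\[
(1-\alpha_1z)^{-1}=\prod_{i>1}(1-\alpha_iz)\sum_m s_mz^m.
\]
If $a\geq2c$, this gives $a^{2c}\leq2^{4c}a^c(2c)^c$. Hence $a\leq32c$.

Next put $N:=\lfloor(p-c)/2\rfloor$. By Theorem~\ref{BL} there is a continuous map $\PP^N\to\C$ which pulls $h$ back to the hyperplane class. The Chern character of a topological bundle on $\PP^N$ lies in $\ZZ[e^h-1]$. Therefore $\sum_i\binom{\alpha_i}{k}\in\ZZ$ for $k\leq N$. Equivalently, $\sum_iT(\alpha_i)\in\ZZ$ for every integer-valued polynomial $T$ of degree $\leq N$.

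Put $M:=\lfloor(N-c)/2\rfloor$ and
\[
B(u):=\binom{u+M}{2M+1}=\frac{u\prod_{j=1}^M(u^2-j^2)}{(2M+1)!}.
\]
The product formula for $\sinh$ gives $|B(u)|\leq4^{-M}e^{\pi|u|}$. For $0\leq j<c$, the integer $\sum_i\alpha_i^jB(\alpha_i)$ thus has absolute value at most $c(32c)^c4^{-M}e^{32\pi c}$. This is less than $1$ by \eqref{range}, so all these sums vanish. The Vandermonde determinant of the distinct $\alpha_i$ now shows that $B(\alpha_i)=0$ for every $i$. Hence $\alpha_i\in\ZZ$.

The Chern classes of $E$ are nonnegative, so $\alpha_i\geq0$. Since $\C$ is non-degenerate and $3p>2(n-3)$, its secant variety is $\PP^{n-1}$ by Zak's theorem on linear normality \cite{Za}. As $n-1<2p+1$, the tangent variety equals the secant variety \cite{FH}. So the section of $E$ given by a general vector of $\CC^n$ has a nonempty zero locus, of codimension $c$ by Bertini's theorem. Thus $c_c(E)\neq0$, and no $\alpha_i$ is zero.
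\end{proof}

We order the roots so that $\alpha_1\leq\dots\leq\alpha_c$, and set
\[
\rho_v:=\#\{i\mid\alpha_i=v\},\qquad P_0(z):=\prod_{i=1}^c\frac{1-z^{\alpha_i+1}}{1-z^{\alpha_i}}.
\]

\section{The Hilbert series}

\begin{pro}\label{hilbert}
Assume that $[Z]$ is proportional to $H^c$. Then $P_X=P_0$.
\end{pro}

\begin{proof}
By assumption,
\[
\frac{\td_j(X)\cdot H^{n-j}}{H^n}=\frac{\sigma^*\td_j(X)\cdot h^{p-j}}{h^p}\qquad(j\leq p).
\]
Lemma~\ref{restrict} gives
\[
\sigma^*\td(X)=\Bigl(\frac h{1-e^{-h}}\Bigr)^{n+1}\frac{P_0(e^{-h})}{P_0(1)}.
\]
On the other hand, Riemann--Roch, Kodaira vanishing and \eqref{PX} give
\[
\Bigl(\frac y{1-e^{-y}}\Bigr)^{n+1}P_X(e^{-y})\equiv\sum_j\bigl(\td_j(X)\cdot H^{n-j}\bigr)y^j\pmod{y^{n+1}}.
\]
Consequently
\[
F:=P_0-\frac{P_0(1)}{P_X(1)}P_X
\]
vanishes to order at least $p+1$ at $z=1$. If $P_0$ is a polynomial, then $\deg F\leq c\leq p$, so $F=0$. Since $P_0(0)=P_X(0)=1$, we are then done.

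Suppose that $P_0$ has a pole. Its poles are roots of unity. Let $b\geq2$ be the largest of their orders as roots of unity. Since $P_0\in\QQ(z)$, the number $e^{2\pi\sqrt{-1}/b}$ is a pole. From now on we regard $P_0$ and $F$ as functions of $y$, where $z=e^{2\pi\sqrt{-1}y}$. The zeros and poles of $P_0$ are fractions with denominator $\leq33c$. Two distinct such fractions differ by at least $2\eta$, where $\eta:=\frac12(33c)^{-2}$. Put $r:=2/b+\eta$, so that $r<3/b$. The circle $|y|=r$ has distance at least $\eta$ from all these fractions.

On this circle $|z|^{\pm1}=O(1)$, and $|1-z^k|^{-1}=O(c^2)$ for $1\leq k\leq33c$. From
\[
\frac{1-z^{\alpha+1}}{1-z^\alpha}=z+\frac{1-z}{1-z^\alpha},\qquad
\frac{1-z^\alpha}{1-z^{\alpha+1}}=z^{-1}+\frac{1-z^{-1}}{1-z^{\alpha+1}}
\]
we get $|P_0|^{\pm1}\leq e^{O(c\log2c)}$ on the circle. The same upper bound holds for $|F|$, because $P_0(1)\leq2^c$ and $P_X$ has nonnegative coefficients.

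We count zeros and poles of $P_0$ in the disc $|y|<r$, with multiplicity. A pole has the form $\pm1/m$ or $\pm2/m$ in lowest terms, and its multiplicity is at most $\#\{i\mid m\text{ divides }\alpha_i\}$. So there are at most $4c\delta$ poles. The number of zeros minus the number of poles is
\[
2\sum_i\bigl(\lfloor(\alpha_i+1)r\rfloor-\lfloor\alpha_ir\rfloor\bigr)\leq4c.
\]
So there are at most $8c\delta$ zeros.

Let $B_0$ and $B_\infty$ be the Blaschke products for the disc formed with these zeros and these poles respectively. Both have absolute value $1$ on the circle. Each factor of $B_0$ has absolute value at least $\eta/r$ at $y=1/b$. The function $P_0B_\infty/B_0$ is holomorphic and has no zeros in the disc. Since $B_\infty(1/b)=0$, the minimum principle gives
\[
|(FB_\infty)(1/b)|=|(P_0B_\infty)(1/b)|\geq e^{-O(c\delta\log2c)}.
\]
But $FB_\infty$ is holomorphic and vanishes to order at least $p+1$ at $y=0$. By the Schwarz lemma,
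\[
|(FB_\infty)(1/b)|\leq2^{-p}e^{O(c\log2c)}.
\]
Hence $p=O(c\delta\log2c)$, contrary to \eqref{range}.
\end{proof}

\begin{cor}\label{sparse}
Under the same assumption, $\rho_v\leq c\delta^2/(v+1)$ for all $v\geq1$.
\end{cor}

\begin{proof}
Write $P_0=\prod_j(1-z^j)^{m_j}$ with $m_j=\rho_{j-1}-\rho_j$. The exponent of the $k$-th cyclotomic polynomial in $P_0$ is $e_k=\sum_{k\mid j}m_j$, which is zero for $k>33c$. Since $P_0$ is a polynomial of degree $c$, we have $e_k\geq0$ and $\sum e_k\varphi(k)=c$. M\"obius inversion gives $|m_j|\leq\sum_{j\mid k}e_k$. Moreover $k=\sum_{d\mid k}\varphi(d)\leq\delta\varphi(k)$ for $k\leq33c$. Therefore
\[
\rho_v=\sum_{j>v}m_j\leq\delta\sum_{k>v}e_k\leq\frac{c\delta^2}{v+1}.\qedhere
\]
\end{proof}

\section{Maps from numerically split bundles to line bundles}

This section is independent of the previous notation.

\begin{them}\label{key}
Let $\alpha_1\leq\dots\leq\alpha_c$ be positive integers. Let $\Delta\geq\max\{2,c\}$ be such that each value $v$ occurs at most $\Delta/(v+1)$ times among them. Let $W$ be a connected projective manifold of dimension
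\[
q\geq5\Delta\log^2(4\Delta),
\]
with an ample line bundle $\OO(1)$ of class $h$ such that $H^{2j}(W,\ZZ)=\ZZ h^j$ for $j\leq c$. Let $E$ be a spanned bundle of rank $c$ with $c(E)=\prod(1+\alpha_ih)$. Suppose that for some integer $t\geq1$ there is an exact sequence
\[
0\to E'\to E\to\bigoplus_{\alpha_i<t}\OO(\alpha_i)\to0.
\]
Then every nonzero map $\phi:E'\to\OO(t)$ is surjective.
\end{them}

\begin{proof}
Put $g:=\#\{i\mid\alpha_i<t\}$. Pushing out along $\phi$ gives an extension $G$ of $\bigoplus_{i\leq g}\OO(\alpha_i)$ by $\OO(t)$, and a generically surjective map $E\to G$. The bundle $G$ is ample. We must show that $E\to G$ is surjective.

Let $V\subset\PP(E)$ be as in Lemma~\ref{bezout}. Its class is $A(\xi_E,h)$, where $A$ is a homogeneous polynomial of degree $c-g-1$ with integer coefficients. The polynomial $A(u,1)$ is monic, because $V$ meets a general fibre in a linear subspace. Put
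\[
L(u):=\prod_{i\leq g}\frac u{u-\alpha_i},\qquad
\Psi(u):=\frac{u^gA(u,1)}{\prod_i(u-\alpha_i)}=\frac{L(u)Q(u)}{\prod_{v\geq t}(u-v)^{r_v}}.
\]
Here common factors have been cancelled, so that $Q\in\ZZ[u]$ is monic and $Q(v)\neq0$ whenever $r_v>0$. We have $0\leq r_v\leq\Delta/(v+1)$ and $\sum r_v=\deg Q+1$.

Write $\Res$ for the sum of the residues at all finite points. The projective bundle formula gives, for $0\leq m\leq q$,
\begin{align*}
\mu_m&:=\xi_E^{g+m}h^{q-m}\cdot V/h^q=\Res\bigl(u^m\Psi(u)\bigr),\\
\nu_m&:=\xi_G^{g+m}h^{q-m}/h^q=\Res\bigl(u^mL(u)/(u-t)\bigr).
\end{align*}
The number $\nu_m$ is the complete symmetric function of degree $m$ in $\alpha_1,\dots,\alpha_g,t$. Hence Lemma~\ref{bezout} yields
\begin{equation}\label{growth}
0\leq\mu_m\leq\nu_m\leq L(t)t^m.
\end{equation}

Let $\beta$ be the largest $v$ with $r_v>0$, and put $r:=r_\beta$. Then $t\leq\beta<\Delta$ and $r\beta\leq\Delta$. It suffices to prove that $\beta=t$ and $r=1$. Indeed, then $Q=1$ and $\mu_q=\nu_q$, so Lemma~\ref{bezout} applies.

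Put $\Lambda:=\log(4\Delta)\geq2$. For every positive integer $b\leq\Delta$ we have
\begin{equation}\label{harm}
\sum_{\alpha_i<b}\frac{\alpha_i}{b-\alpha_i}\leq\sum_{v=1}^{b-1}\frac\Delta{b-v}\leq\Delta\Lambda.
\end{equation}
Set $K:=\lceil3\Delta\Lambda\rceil$, and for $\alpha_i<\beta$ set $k_i:=\lceil\Lambda\beta/(\beta-\alpha_i)\rceil$. Then $\theta_i:=(\alpha_i/\beta)^{k_i}\leq1/(4\Delta)$. Consider
\[
T(u)=\sum_mT_mu^m:=u^K(u^{6\beta}-\beta^{6\beta})^{r-1}\prod_{\alpha_i<\beta}(u^{k_i}-\alpha_i^{k_i}).
\]
By \eqref{harm}, $\sum k_i\leq c+\Lambda(c+\Delta\Lambda)$. Therefore
\[
\deg T\leq\Delta(\Lambda^2+4\Lambda+8)\leq5\Delta\Lambda^2\leq q.
\]
So \eqref{growth} gives
\[
|\Res(T\Psi)|\leq L(t)\sum_m|T_m|t^m\leq L(t)\,t^K(2\beta^{6\beta})^{r-1}\prod_{\alpha_i<\beta}\beta^{k_i}(1+\theta_i).
\]
On the other hand, the only pole of $T\Psi$ is a simple pole at $\beta$. Since $Q(\beta)$ is a nonzero integer,
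\[
|\Res(T\Psi)|\geq\frac{L(\beta)\,\beta^K(6\beta^{6\beta})^{r-1}}{\prod_{t\leq v<\beta}(\beta-v)^{r_v}}\prod_{\alpha_i<\beta}\beta^{k_i}(1-\theta_i).
\]
As $\prod(1-\theta_i)/(1+\theta_i)\geq1-2\sum\theta_i\geq1/2$, we obtain
\begin{equation}\label{compare}
(\beta/t)^K\,3^{r-1}\leq2\,\frac{L(t)}{L(\beta)}\prod_{t\leq v<\beta}(\beta-v)^{r_v}.
\end{equation}

By \eqref{harm} and the inequality $1-t/\beta\leq\log(\beta/t)$,
\[
\frac{L(t)}{L(\beta)}=\prod_{i\leq g}\Bigl(1+\Bigl(1-\frac t\beta\Bigr)\frac{\alpha_i}{t-\alpha_i}\Bigr)\leq(\beta/t)^{\Delta\Lambda}.
\]
Furthermore
\[
\sum_{t\leq v<\beta}r_v\leq\sum_{t\leq v<\beta}\frac\Delta{v+1}\leq\Delta\log(\beta/t).
\]
Since $\beta-v\leq\Delta$, the product in \eqref{compare} is also at most $(\beta/t)^{\Delta\Lambda}$. It follows that
\[
(\beta/t)^{\Delta\Lambda}\,3^{r-1}\leq2.
\]
If $\beta>t$, then $\log(\beta/t)\geq1/\beta>1/\Delta$, and the left side exceeds $4\Delta$. Hence $\beta=t$, and then $r=1$.
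\end{proof}

\section{Equations of the variety of minimal rational tangents}

We return to $X$ and $\C$. Let $I\subset S$ be the ideal of $\C$. We call a sequence of forms $F_1,\dots,F_g\in I$ {\it transversal} if their differentials are independent at every point of $\C$. Then $g\leq c$.

The zero scheme $Y$ of such a sequence is an integral complete intersection which is smooth along $\C$. Indeed, every component of $Y$ has dimension at least $p\geq c$, so it meets $\C$. Along the connected set $\C$, the scheme $Y$ is smooth of codimension $g$. Thus $Y$ is an irreducible, generically reduced complete intersection, and so it is reduced.

For $J=(F_1,\dots,F_g)$ we consider the extended Rees algebra
\[
\A(J):=S[x_0,Jx_0^{-1}]\cong S[x_0,y_1,\dots,y_g]/(x_0y_1-F_1,\dots,x_0y_g-F_g),
\]
where $\deg x_0=1$ and $\deg y_i=\deg F_i-1\geq1$. Its Hilbert series is
\begin{equation}\label{rees}
\frac1{(1-z)^{n+1}}\prod_{i=1}^g\frac{1-z^{\deg F_i}}{1-z^{\deg F_i-1}}.
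\end{equation}
Filter $R$ by the order of vanishing at $x$. Sending an element $u\in R_k$ of order $m$ to $u_mx_0^{k-m}$ embeds the ring $\gr R$ in $S[x_0^{\pm1}]$.

\begin{lem}\label{inside}
Let $J$ be generated by a transversal sequence. If $J_{k+1}=I_{k+1}$, then $\gr R_k\subset\A(J)_k$.
\end{lem}

\begin{proof}
Let $u\in R_k$ have order $m=k+j$. There is nothing to prove if $j\leq0$. Otherwise, by Lemma~\ref{mult}, the partial derivatives of $u_m$ of order $j-1$ lie in $I_{k+1}=J_{k+1}$. By Euler's formula, those of lower order also lie in $J$. So $u_m$ belongs to the $j$-th symbolic power of the prime ideal $J$. This power is $J^j$, since $J$ is a complete intersection.
\end{proof}

\begin{pro}\label{equations}
Assume that $[Z]$ is proportional to $H^c$. Then $I$ is generated by a transversal sequence of degrees $\alpha_1+1,\dots,\alpha_c+1$.
\end{pro}

\begin{proof}
Put $\Delta:=c\delta^2$. By Corollary~\ref{sparse}, Theorem~\ref{BL} and \eqref{range}, the numerical and topological hypotheses of Theorem~\ref{key} hold for $E|_W$ whenever $W\subset\C$ is a connected submanifold of codimension at most $c$.

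We prove the following statement by induction on $t\geq1$.
\begin{quote}
$(*_t)$ There is a transversal sequence $F_1,\dots,F_g$, where $g=\#\{i\mid\alpha_i<t\}$ and $\deg F_i=\alpha_i+1$, which generates $I$ in degrees $\leq t$.
\end{quote}
For $t=1$ this is the non-degeneracy of $\C$. Assume $(*_t)$, and let $J$ and $Y$ be as above. If $g=c$, then $Y=\C$ and the proposition is proved. So suppose $g<c$. The differentials give an exact sequence
\[
0\to E'\to E\to\bigoplus_{i\leq g}\OO(\alpha_i)\to0,\qquad E'=N_{\C/Y}(-1).
\]

Let $F\in I_{t+1}\setminus J_{t+1}$, and let $j\geq1$ be the order of $F|_Y$ along $\C$. Its leading term is a nonzero map
\[
\phi:{\rm Sym}^jE'\to\OO(t+1-j).
\]
We claim that $j=1$. A vector $v\in\CC^n$ gives a section of $E$. Let $W_v\subset\C$ be the zero locus of its image in $\bigoplus_{i\leq g}\OO(\alpha_i)$. For general $v$, $W_v$ is smooth and connected of codimension $g$, and $v$ gives a section $\bar v$ of $E'|_{W_v}$.

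The pairs $(w,v)$ with $w\in W_v$ form a vector bundle over $\C$. This bundle surjects onto $E'$, and its total space dominates $\CC^n$. Hence, for general $v$, the map
\[
\phi(\bar v^{\,j-1}\cdot{-}):E'|_{W_v}\to\OO(t+1-j)
\]
is nonzero. If $j\geq2$, multiplying it by a nonzero section of $\OO_{W_v}(j-1)$ gives a map to $\OO(t)$ which is neither zero nor surjective. This contradicts Theorem~\ref{key}, and the claim follows.

Now Theorem~\ref{key}, applied on $\C$, shows that $\phi:E'\to\OO(t)$ is surjective. This holds for every $F\in I_{t+1}\setminus J_{t+1}$. Therefore our sequence remains transversal when we add representatives of a basis of $I_{t+1}/J_{t+1}$. Let $r$ be the number of forms added and $J'$ the resulting ideal. It remains to show that $r=\rho_t$.

The kernel of the surjection $E'\to\OO(t)^{\oplus r}$ is a vector bundle of rank $c-g-r$. Since $p\geq c$, it follows that $(1+th)^r$ divides $\prod_{i>g}(1+\alpha_ih)$ as a polynomial in $h$. Hence $r\leq\rho_t$. On the other hand, Proposition~\ref{hilbert} and \eqref{rees} give
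\[
\dim R_t=\dim\A(J')_t+\rho_t-r.
\]
Lemma~\ref{inside} now implies $r\geq\rho_t$. This proves $(*_{t+1})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If (i) holds, ${\rm Spec}\,R$ is an isolated complete intersection singularity of dimension $n+1$. Its link is $(n-1)$-connected \cite{Ham} and is a circle bundle over $X$. The Gysin sequence gives (ii). Clearly (ii) implies (iii).

Assume (iii), and let $F_1,\dots,F_c$ be as in Proposition~\ref{equations}. By Lemma~\ref{inside}, $\gr R\subset\A(I)$. The two rings have the same Hilbert series by Proposition~\ref{hilbert}, so they are equal. Choose elements of $R_{\alpha_i}$ with initial forms $F_i$. They define a graded homomorphism
\[
\CC[x_0,\dots,x_n,y_1,\dots,y_c]\to R.
\]
Give $x_0$ order $0$, each of $x_1,\dots,x_n$ order $1$, and $y_i$ order $\alpha_i+1$. The associated graded map is the presentation of $\A(I)$ above. The filtrations are finite in each degree. So the homomorphism is surjective, and its kernel is generated by lifts of the $c$ elements $x_0y_i-F_i$. This proves (i) and the last assertion of the theorem.
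\end{proof}

\section{Chains of two lines}

In this section we do not assume any of (i)--(iii). The identity \eqref{link} below, which compares a cohomology class at two points of a line, is also used in \cite[Section 2]{JL}.

\begin{pro}\label{two}
If $n\geq c^2+4c$ in addition to \eqref{range}, then $[Z]=\lambda H^c$, where $\lambda:=\alpha_1\cdots\alpha_c$.
\end{pro}

\begin{proof}
We use rational cohomology. Put $\gamma:=\lambda H^c-[Z]$. By Lemma~\ref{restrict}, $\sigma^*\gamma=0$, so $\gamma\cdot[Z]\cdot H=0$. By the hard Lefschetz theorem,
\begin{equation}\label{idem}
\gamma\cdot[Z]=0,\qquad\text{and hence}\qquad\gamma^{c+1}=\lambda^cH^{c^2}\gamma.
\end{equation}

Let $M$ be a resolution of the projective variety parametrizing the covering family of lines, and let $U\to M$ be the universal $\PP^1$-bundle. Let $\Gamma\in H^{2c}(X\times X)$ be the push-forward of the fundamental class of $U\times_MU$. Its restriction to $\{x\}\times X$ is $[Z]$. Subscripts $1,2$ will denote pull-backs from the two factors. By the Leray--Hirsch theorem, the pull-back of $\gamma$ to $U$ is $\theta'+\theta H$ with $\theta,\theta'\in H^*(M)$. So on $U\times_MU$ we have
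\begin{equation}\label{link}
\gamma_1-\gamma_2=\theta\,(H_1-H_2).
\end{equation}

Take any $\omega\in H^{2c}(X)$ and put $\Theta:=\Gamma\cdot\omega_1\gamma_1[Z]_2$. By \eqref{idem},
\[
\lambda^cH_1^{c^2}\Theta=\Gamma\cdot\omega_1(\gamma_1-\gamma_2)^{c+1}[Z]_2.
\]
By \eqref{link} and the projection formula, this class is divisible by $(H_1-H_2)^{c+1}$ in $H^*(X\times X)$.

The intersection form is non-degenerate on the subring
\[
\QQ[H_1,H_2]/(H_1^{n+1},H_2^{n+1})\subset H^*(X\times X).
\]
The orthogonal projection onto it is linear over this subring and preserves K\"unneth bidegrees. So the projection of $\Theta$ is $H_1^{2c}H_2^c\,\Pi$, where $\Pi$ is a form of degree $c$ in $H_1,H_2$. The subring has no relations in degrees $\leq n$, and $c^2+4c\leq n$. Since $\lambda\neq0$, we conclude that $(H_1-H_2)^{c+1}$ divides $\Pi$ as a polynomial. Thus $\Pi=0$. In particular,
\[
0=\Theta\cdot H_1^{n-2c}H_2^{n-2c}=(\omega\gamma H^{n-2c})\,([Z]^2H^{n-2c}).
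\]
The last factor equals $\lambda[Z]\cdot H^{n-c}$, which is positive. Hence $\omega\gamma H^{n-2c}=0$ for every $\omega$. By Poincar\'e duality and the hard Lefschetz theorem, $\gamma=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sqrt}]
If $c=0$, then $X\cong\PP^n$ by \cite{KO}. Suppose $1\leq c\leq\sqrt n-2$. Then $n\geq c^2+4c$. Since $\delta=O_\varepsilon(c^\varepsilon)$, the inequality \eqref{range} holds once $n$ exceeds an absolute constant. Proposition~\ref{two} gives condition (iii), and Theorem~\ref{main} applies.
\end{proof}

\end{document}
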